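\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\sU}{\mathsf U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\USS}{\mathrm{SS}}
\newcommand{\ul}{\underline}
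\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\RG}[1]{\langle#1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cind}{c-Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}

\title{Non-admissibility of all universal supersingular representations of split groups over $F\ne\Qp$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F\neq\Qp$ be a finite extension of $\Qp$, and let $G$ be a split connected reductive group over $F$ which is not a torus. We show that every universal supersingular representation of $G(F)$ is non-admissible and has infinitely many non-isomorphic supersingular subquotients. There is no condition on $p$, on the ramification of $F$, or on the Serre weight. The proof finds the given weight in the quotient of a space of mod $p$ automorphic forms by its ordinary parts.
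\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $F/\Qp$ be a finite extension, $G$ the group of $F$-points of a split connected reductive group, and $K\subset G$ a hyperspecial subgroup. Let $\sigma$ be a Serre weight, that is, an irreducible smooth representation of $K$ over $\F=\ov{\F}_p$. A character $\chi$ of the Hecke algebra $\cH(\sigma)=\End_G(\cind_K^G\sigma)$ defines a representation
\[
M(\sigma,\chi):=\cind_K^G\sigma\otimes_{\cH(\sigma)}\chi .
\]
Every irreducible admissible representation is a quotient of one of these. When $\chi$ is supersingular we write $\USS(\sigma)=M(\sigma,\chi)$ and call it a \emph{universal supersingular representation}. It is independent of $\chi$ up to an unramified twist. By \cite{AHHV}, any $M(\sigma,\chi)$ is built from a universal supersingular representation of a Levi subgroup.

For $\GL_2(\Qp)$, Breuil \cite{Br} proved that $\USS(\sigma)$ is irreducible and admissible. For $\GL_2(F)$ with $F\ne\Qp$ it is not admissible \cite{Sch,Hen,Schr,Wu}, and \cite{BP} constructs infinitely many irreducible quotients in the generic unramified case.

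In higher rank, the closest earlier work is that of Feng, Lee, Li, McDonald and Reddy \cite{FLLMR}. They prove that $\USS(\sigma)$ is non-admissible and of infinite length under four hypotheses: $G=\GL_n$ with $n\ge3$, the field $F$ is unramified, $\sigma$ is $3n$-deep, and the alcove of $\sigma$ is special. Their proof uses weight cycling and the Emerton--Gee stack.

\subsection{Result and method}
We remove all four hypotheses when $F\ne\Qp$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Suppose that $F\ne\Qp$ and that $G$ is not a torus. Let $\sigma$ be any Serre weight. Then $\USS(\sigma)$ is non-admissible. It has an irreducible admissible quotient and infinitely many non-isomorphic irreducible admissible supersingular subquotients. In particular, it has infinite length.
\end{thm}

Call $\chi$ \emph{ordinary} if it extends, along the Satake homomorphism, to the Hecke algebra of the maximal torus.

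\begin{cor}[Corollary \ref{cor:main}]
Suppose that $F\neq\Qp$. Then $M(\sigma,\chi)$ is admissible if and only if it has finite length, if and only if $\chi$ is ordinary.
\end{cor}

We prove nothing for $F=\Qp$, and so do not recover that case of \cite{FLLMR}; see Remark \ref{rmk:Qp}.

The proof uses no Galois representations. Let $\Omega$ be a space of mod $p$ automorphic forms for a cocompact lattice in $G$. Each simple root $\beta$ gives a subrepresentation $Y^\beta\subset\Omega$ generated by $\beta$-ordinary forms. Since $\Omega$ is $K$-injective, explicit functions on $K$ produce a map $\sigma\to\Omega/\sum_\beta Y^\beta$. The difficulty is to see that its supersingular component is non-zero.

For this we pass to smaller and smaller Levi subgroups by \emph{residues}, which are connecting maps in the first homology of unipotent radicals. In \S\ref{sec:rep} we show that, for $F\ne\Qp$, representations built from parabolic inductions do not contribute to the iterated residue. In \S\ref{sec:wt} we show that every Serre weight has a non-zero iterated residue. Together these attach a subquotient of $\USS(\sigma)$ to each generic ordinary eigenvalue of $\Omega$.

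Such eigenvalues are produced in \S\ref{sec:global}, in two ways. With coefficients in the skew field of an Iwasawa algebra we find a transcendental eigenvalue, which gives non-admissibility. A trace formula shows that the eigenvalues in $\F$ are Zariski dense, which gives infinitely many subquotients.

Several ingredients have precedents. Cocompact lattices are used to construct supersingular representations in \cite{HKV}. Proposition \ref{prop:hom} is a variant of computations on Bruhat cells due to Hauseux \cite{Hau}, and \S\ref{sub:ord} follows Emerton's theory of ordinary parts \cite{Em}. The expectation that supersingular representations lie just above a principal series socle comes from \cite{BP}.

\subsection{Notation}
Let $\cO$, $\varpi$ and $k\subset\F$ be the ring of integers, a uniformizer and the residue field of $F$. Put $d=[F:\Qp]$ and $\#k=p^f$. We assume throughout that $d\ge2$. Groups over $\cO$ and their $F$-points are denoted by the same letter, and a subscript $0$ denotes $\cO$-points. Thus $K=G_0$, and $K_n$ ($n\geq1$) is its $n$th congruence subgroup. Passing to a $z$-extension does not change $M(\sigma,\chi)$, so we assume that $G^{\rm der}$ is simply connected.

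Fix a split maximal torus $T$ and a set $\Delta$ of simple roots. Let $B=TU$ be the Borel subgroup of the \emph{negative} roots, and let $\ov U$ be opposite to $U$. For a positive root $\delta$, let $u_\delta:\mathbf G_a\to U$ be the root subgroup of $-\delta$. For $\beta\in\Delta$, let $z_\beta:U\to\mathbf G_a$ be the homomorphism which satisfies $z_\beta(u_\beta(a))=a$ and kills the other root subgroups. Fix a dominant cocharacter $\omega_\beta$ which is orthogonal to $\Delta\setminus\beta$ but not to $\beta$.

For $J\subset\Delta$, let $L_J$ be the standard Levi subgroup, $W_J$ its Weyl group, and $B_J=TU_J=B\cap L_J$. Whenever $\alpha\in J$ is given, we write $J'=J\setminus\alpha$, and $L_{J'}N\subset L_J$ is the parabolic subgroup containing $B_J$. The maximal parabolic subgroups of $G$ containing $B$ are $P^\beta=L^\beta N^\beta$, with $L^\beta=L_{\Delta\setminus\beta}$. All representations are smooth, and groups act on induced representations by right translation.

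\section{Representation theory}\label{sec:rep}

\subsection{Preliminaries}

\subsubsection*{Hecke algebras}
Put $M=\cind_K^G\sigma$. The Satake homomorphism \cite{Her} identifies $\cH(\sigma)$ with the monoid algebra of the dominant cocharacters. Let $T_\beta$ correspond to $\omega_\beta$. A character is supersingular if it kills every $T_\beta$, and ordinary if it kills none. By \cite[Proposition 1.1 and Theorem 1.2]{HV}, there is an embedding
\begin{equation}\label{eq:HV}
M[T_\beta^{-1}]\hookrightarrow\Ind_{P^\beta}^G\bigl(\cind_{L^\beta_0}^{L^\beta}\sigma_{N^\beta_0}\bigr)
\end{equation}
under which $T_\beta$ is induced by the central element $\omega_\beta(\varpi)$ of $L^\beta$.

\subsubsection*{Coefficients}
Let $D$ be a division algebra over $\F$. Representations are on $D$-vector spaces, except that $\sigma$, $M$ and the function spaces $C^\infty$ and $C_c^\infty$ are over $\F$. A representation of $G$ is \emph{admissible} if its $K_n$-invariants are finite-dimensional over $D$ for all $n$.

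For large $n$ the ring $D[\![K_n]\!]$ is noetherian, because its graded ring is a polynomial ring over $D$. By duality, admissibility is therefore stable under subquotients and extensions. A non-zero admissible representation has a simple subrepresentation: take the span of the $K_1$-invariants of a non-zero subrepresentation for which they have the least dimension.

\subsubsection*{Homology}
Write a unipotent group $N$ over $F$ as an increasing union of compact open subgroups $N_{(n)}$, and put
\[
H_i(N,Y)=\varinjlim_n\mathrm{Tor}_i^{\F[\![N_{(n)}]\!]}(\F,Y).
\]
This is a homological $\delta$-functor with $H_0(N,Y)=Y_N$. It commutes with filtered colimits and has Hochschild--Serre spectral sequences. If $Y$ is a smooth representation of a Borel or parabolic subgroup in which $N$ is normal, then so is $H_i(N,Y)$. We have
\begin{equation}\label{eq:van}
H_i(N,\F)=0\quad(i>0),\qquad H_i(F,C_c^\infty(F))=0\quad(i<d).
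\end{equation}
The first assertion reduces to $N=F$, where the colimit of the groups $\bigwedge^i(p^{-n}\cO\otimes_{\Z_p}\F)$ vanishes. The second follows from Poincar\'e duality for $p^{-n}\cO\simeq\Z_p^d$, over which $C^\infty_c(F)$ is injective.

Poincar\'e duality also identifies $H_i(N^\beta,\pi)$, up to a twist, with the localization of $H^{\dim_{\Qp}N^\beta-i}(N^\beta_0,\pi)$ for the Hecke action. Hence \cite[II, Theorem 3.4.7]{Em} and \cite[Theorems B and C]{Hey} give the following.

\begin{thm}\label{thm:adm}
If $\pi$ is an admissible representation of $G$ over $\F$, then $H_i(N^\beta,\pi)$ is an admissible representation of $L^\beta$. In particular, $\omega_\beta(\varpi)$ acts on it locally finitely, with finitely many eigenvalues.
\end{thm}

\subsection{Eisenstein representations}
Let $J\subset\Delta$, $\mu\in X_*(T)$ and $t=\mu(\varpi)$. Let $U^>$, $U^=$ and $U^<$ be the subgroups of $U_J$ on whose Lie algebras $\mu$ has positive, zero and negative weights. Put $B^\le=TU^=U^<$.

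\begin{defn}
A \emph{$\mu$-cell} of $B_J$ is a representation $\cind_{B^\le}^{B_J}\rho=C_c^\infty(U^>)\otimes\rho$, where $t$ acts on $\rho$ locally finitely over $D$.

For $\beta\in J$, let $\cE_{J,\beta}$ be the class of representations of $B_J$ having an exhaustive ascending filtration, possibly transfinite, by $\mu$-cells with $\mu\in W_J\omega_\beta$. If cells for all $\beta\in J$ are allowed, we call the representation \emph{Eisenstein}. These terms apply to representations of $L_J$ by restriction.
\end{defn}

For $J=\emptyset$, only the zero representation is Eisenstein. Note that $U^<$ acts trivially on $\rho$. Indeed, a finite-dimensional $t$-stable subspace is fixed by an open subgroup of $U^<$, and hence by all its conjugates under powers of $t$.

\begin{lem}\label{lem:cell}
Every subrepresentation of a $\mu$-cell $\cind\rho$ is $\cind\rho'$ for some $\rho'\subset\rho$. Consequently, the classes above are stable under subquotients, extensions and filtered colimits.
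\end{lem}

\begin{proof}
Let $Y$ be a subrepresentation, $A=U^>$, and $\rho'=\{x\in\rho\mid 1_{A_0}\otimes x\in Y\}$. We have $t(1_{A_0}\otimes x)=1_{tA_0t^{-1}}\otimes tx$. Summing translates gives $t\rho'\subset\rho'$, and so $t\rho'=\rho'$ by local finiteness. Hence $Y\supset C_c^\infty(A)\otimes\rho'$.

Suppose that the image of $Y$ in $C_c^\infty(A)\otimes\rho/\rho'$ is non-zero. Applying a power of $t$, we find in it a non-zero function supported on $A_0$. As $A_0$ is pro-$p$, we find one which is also $A_0$-invariant. This contradicts the definition of $\rho'$. So $Y=C_c^\infty(A)\otimes\rho'$. Finally, $\rho'$ is $B^\le$-stable, being the image of $Y$ under evaluation at $1$.
\end{proof}

\begin{lem}\label{lem:ind}
Let $\tau$ be a representation of $L^\beta$, and let $t=\omega_\beta(\varpi)$ act on $\Ind_{P^\beta}^G\tau$ through $\tau$.
\begin{enumerate}
\item If $t$ is locally finite on $\tau$, then $\Ind_{P^\beta}^G\tau\in\cE_{\Delta,\beta}$.
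\item Let $\tau$ be any representation over $\F$, let $X\subset\Ind_{P^\beta}^G\tau$ be an $\F[t^{\pm1}][G]$-submodule, and let $V$ be a $D[t^{\pm1}]$-module of finite dimension over $D$. Then $X\otimes_{\F[t^{\pm1}]}V\in\cE_{\Delta,\beta}$.
\end{enumerate}
\end{lem}

\begin{proof}
The Bruhat filtration has graded pieces $\cind_{B\cap w^{-1}P^\beta w}^B\tau^w$. For $\mu=w^{-1}\omega_\beta$ we have $B\cap w^{-1}P^\beta w=B^\le$, and $\mu(\varpi)$ acts on $\tau^w$ as $t$. This proves (1).

The proof of Lemma \ref{lem:cell} used local finiteness only to get $t\rho'=\rho'$, which is automatic for $\F[t^{\pm1}]$-submodules. So the graded pieces of $X$ have the form $\cind\rho_w$. Hence $X\otimes V$ is filtered by quotients of the cells $\cind(\rho_w\otimes_{\F[t^{\pm1}]}V)$.
\end{proof}

\begin{prop}\label{prop:hom}
Let $\alpha,\beta\in J$ and $Y\in\cE_{J,\beta}$.
\begin{enumerate}
\item If $\beta=\alpha$, then $H_1(N,Y)=0$.
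\item If $\beta\ne\alpha$, then $H_0(N,Y)$ and $H_1(N,Y)$ belong to $\cE_{J',\beta}$.
\end{enumerate}
In particular, $H_1(N,-)$ takes Eisenstein representations of $B_J$ to Eisenstein representations of $B_{J'}$.
\end{prop}

\begin{proof}
We may assume that $Y=\cind\rho$ is a $\mu$-cell. If $N'\subset N\cap B^\le$ is normal in $B_J$, then
\begin{equation}\label{eq:fib}
H_i(N',Y)=\cind_{B^\le}^{B_J}H_i(N',\rho).
\end{equation}
Indeed, $N'$ acts $C_c^\infty(B^\le\backslash B_J)$-linearly on $Y$. So the left side is the space of compactly supported sections of an equivariant sheaf on $B^\le\backslash B_J$. Its stalk is $H_i(N',\rho)$, because homology commutes with filtered colimits.

Suppose first that $N\cap U^>\ne1$. Ordering roots by height, filter $N$ by subgroups normal in $B_J$ whose successive quotients are root subgroups. Let $N'$ be the largest term contained in $B^\le$, and $N''$ the next one. Then $N''/N'$ is a root subgroup of $U^>$. By \eqref{eq:van} and \eqref{eq:fib}, $H_a(N''/N',H_b(N',Y))=0$ for $a<d$ and all $b$. Hence $H_i(N,Y)=0$ for $i<d$, and in particular for $i\le1$.

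Suppose now that $N\cap U^>=1$. Then the $J'$-dominant $W_{J'}$-conjugate of $\mu$ is $J$-dominant, so $\mu\in W_{J'}\omega_\beta$. As $N\cap U^<$ acts trivially on $\rho$, \eqref{eq:van} gives $H_i(N,\rho)=H_i(N\cap U^=,\rho)$. If $\beta=\alpha$, then $\mu=\omega_\alpha$ and $N\cap U^==1$, which proves (1). In general $t$ centralizes $N\cap U^=$. So $\rho$ is a union of finite-dimensional subspaces stable under $t$ and under any given compact open subgroup of $N\cap U^=$. Their homology is finite-dimensional, so $t$ is locally finite on $H_i(N,\rho)$. By \eqref{eq:fib}, $H_i(N,Y)$ is a $\mu$-cell of $B_{J'}$.
\end{proof}

\subsection{The residue argument}
For $I\subset J$, let $U_{J,0}$ act on $C^\infty(\cO^I)$ by translation through $(z_\beta)_{\beta\in I}$. Put $Q=C^\infty(\cO)/\F$ and
\[
\cC_{J,I}=\Ind_{U_{J,0}}^{L_{J,0}}C^\infty(\cO^I),\quad \cC_J=\cC_{J,J},\quad \cC_J^\beta=\cC_{J,J\setminus\beta},\quad
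\cQ_J=\cC_J\Big/\sum_{\beta\in J}\cC_J^\beta=\Ind_{U_{J,0}}^{L_{J,0}}Q^{\otimes J}.
\]
Thus $\cQ_\emptyset=C^\infty(T_0)$.

Let $\alpha\in J$, and let $R\subset\cQ_J$ be a subspace. A \emph{cycle} in $R$ is a finite relation $\sum_sy_sw_s=0$, with $w_s\in R$ and $y_s=\sum_ny_s(n)n$ in the augmentation ideal of $\F[N_0]$. Lift $w_s$ to $\tilde w_s\in\cC_J$, and write $\sum_sy_s\tilde w_s=\sum_\beta w^\beta$ with $w^\beta\in\cC_J^\beta$. The \emph{residue} of the cycle is the image in $\cQ_{J'}$ of the restriction of $w^\alpha$ to $L_{J',0}$. Explicitly, it is the function
\begin{equation}\label{eq:res}
\ell\longmapsto\sum_s\sum_{n}y_s(n)\,\tilde w_s(\ell)\big|_{z_\alpha=z_\alpha(\ell n\ell^{-1})}\ \in Q^{\otimes J'}.
\end{equation}
In this formula $\tilde w_s(\ell)$ may be replaced by any lift of $w_s(\ell)$. Let $\Res_\alpha(R)\subset\cQ_{J'}$ be the $L_{J',0}$-subrepresentation generated by the residues of the cycles in $R$.

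\begin{defn}
Let $Y$ be a representation of $L_J$, and let $\theta:\cC_J\to Y$ be $L_{J,0}$-equivariant. Let $Y^\beta$ be the subrepresentation generated by $\theta(\cC_J^\beta)$. We call $\theta$ \emph{adapted} if $Y^\beta\in\cE_{J,\beta}$ for all $\beta\in J$. We write $\ov\theta:\cQ_J\to\ov Y=Y/\sum_\beta Y^\beta$ for the induced map. For a character $\eps$ of $T(k)$, let $Y_\eps$ be the subrepresentation generated by the image of $\Ind_{B_J(k)}^{L_J(k)}\eps\subset\cC_{J,\emptyset}$.
\end{defn}

\begin{lem}\label{lem:step}
Let $\theta$ be adapted, $\alpha\in J$, and $Y'=(Y^\alpha)_N$.
\begin{enumerate}
\item The map $\cC_J^\alpha\to Y'$ factors through restriction to $L_{J',0}$. The resulting map $\theta':\cC_{J'}\to Y'$ is adapted, and $Y'_\eps\simeq(Y_\eps)_N$.
\item If a subrepresentation $Z\subset\ov Y$ contains $\ov\theta(R)$, then $\ov{\theta'}(\Res_\alpha R)$ lies in a subrepresentation of $\ov{Y'}$ which is an extension of a quotient of $H_1(N,Z)$ by an Eisenstein representation.
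\end{enumerate}
\end{lem}

\begin{proof}
Put $P=L_{J'}N$, so that $\cC_J^\alpha=\Ind_{P_0}^{L_{J,0}}\cC_{J'}$. Let $w\in\cC^\alpha_J$ vanish on $P_0$, and let $A\subset N_0$ be an open subgroup fixing $w$. The only fixed point of $A$ on $P_0\backslash L_{J,0}$ is the base point. So the support of $w$ has a finite open partition which $A$ permutes without fixing a part. The orbits have size divisible by $p$, so $w$ dies in the $A$-coinvariants. This gives $\theta'$.

For $\beta\in J'$, the space $\theta'(\cC_{J'}^\beta)$ lies in the image of $(Y^\alpha\cap Y^\beta)_N$. So $\theta'$ is adapted by Proposition \ref{prop:hom}(2). The map $(Y_\eps)_N\to Y'$ has image $Y'_\eps$ by the Iwasawa decomposition. It is injective because $H_1(N,Y^\alpha/Y_\eps)=0$.

For (2), let $\tilde Z\subset Y$ be the preimage of $Z$, and put $Y''=\sum_{\beta\ne\alpha}Y^\beta$. Consider
\[
0\to Y^\alpha/(Y^\alpha\cap Y'')\to\tilde Z/Y''\to Z\to0.
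\]
For a cycle in $R$ we have $\theta(w^\alpha)\equiv\sum y_s\theta(\tilde w_s)$ modulo $Y''$. So $\theta(w^\alpha)$ lies in the kernel of $Y'\to(\tilde Z/Y'')_N$. This kernel is an extension of a quotient of $H_1(N,Z)$ by a quotient of $(Y^\alpha\cap Y'')_N$. The latter is Eisenstein by Proposition \ref{prop:hom}(2).
\end{proof}

\begin{prop}\label{prop:nonEis}
Let $J=\{\alpha_1,\dots,\alpha_m\}$ and $R\subset\cQ_J$. Suppose that $\Res_{\alpha_m}\cdots\Res_{\alpha_1}(R)$ contains the character $\eps$. If $\theta:\cC_J\to Y$ is adapted and $(Y_\eps)_{U_J}\ne0$, then $\ov\theta(R)$ lies in no Eisenstein $L_J$-subrepresentation of $\ov Y$.
\end{prop}

\begin{proof}
For $J=\emptyset$, the hypotheses say that $\eps\in R$ and $\theta(\eps)\neq0$. The inductive step is Lemma \ref{lem:step} with $\alpha=\alpha_1$, combined with Proposition \ref{prop:hom}.
\end{proof}

\section{Residues of Serre weights}\label{sec:wt}

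This section proves the following statement.

\begin{prop}\label{prop:wt}
For every Serre weight $\sigma$, there are a $K$-equivariant map $\varphi:\sigma\to\cQ_\Delta$ and an ordering $\alpha_1,\dots,\alpha_r$ of $\Delta$ such that $\Res_{\alpha_r}\cdots\Res_{\alpha_1}(\varphi(\sigma))$ contains a character $\eps$ of $T(k)$.
\end{prop}

\subsection{Algebraic models}
For a split group $H$, put $\ul H=(H_\F)^{\Z/f}$, and embed $H(k)$ in $\ul H$ by $h\mapsto(\mathrm{Frob}_p^i\,h)_i$. The \emph{digits} of a weight $\mu=(\mu_i)$ of $\ul T$ are the integers $\mu_{\beta,i}=\RG{\mu_i,\beta^\vee}$. We write $\nu[i]$ for $\nu\in X^*(T)$ placed in the $i$th factor, and $\partial_{\delta,i}$ for the tangent vector of $u_\delta$ in the $i$th factor. Choose fundamental weights $\eta_\beta$, and put $\eta=\sum\eta_\beta$. The weight $\sigma$ is the restriction of a simple $\ul G$-module whose highest weight $\lambda$ has digits in $[0,p-1]$.

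In each component of the Dynkin diagram, choose an end vertex as the \emph{base vertex}. Take the end of a longest arm in types $D$ and $E$, and the short end in types $B$, $C$, $F$ and $G$. The diagram is then a rooted forest, and inspection gives two facts.
\begin{itemize}
\item[(D1)] We have $\sum_{\gamma\in\Delta\setminus\beta}|\RG{\gamma,\beta^\vee}|\le3$, and $\RG{\gamma,\beta^\vee}=-1$ if $\gamma$ is the parent of $\beta$.
\item[(D2)] If $\gamma$ is not a base vertex and a positive root $\delta$ is supported on $\gamma$ and its descendants, then $\gamma^\vee$ has coefficient at most $1$ in $\delta^\vee$.
\end{itemize}
For (D2), note that $\gamma$ and its descendants form a diagram of type $A$, $C$, $D$, $B_3$, $E_6$ or $E_7$, for which $\eta_\gamma$ is minuscule.

We now choose a set $\Sigma\subset\Delta$, integers $c_\beta$ for $\beta\in\Sigma$, and \emph{colours} $j(\beta)\in\Z/f$ for $\beta\in\Delta$.
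\begin{itemize}
\item If $F$ is ramified, put $\Sigma=\Delta$, $c_\beta=0$ and $j(\beta)=0$.
\item If $F$ is unramified, so that $f\geq 2$, let $\Sigma$ be the set of $\beta$ for which some $\lambda_{\beta,i}$ equals $p-1$. For $\beta\in\Sigma$, let $j(\beta)$ be such an index and $c_\beta=p-1$. Give a base vertex outside $\Sigma$ any colour, different from that of its child if the child lies in $\Sigma$. If $\beta\notin\Sigma$ has parent $\gamma$, put $j(\beta)=j(\gamma)-1$.
\end{itemize}

Let $a\in\cO$ act on polynomials in a variable $x_\beta$ by $x_\beta\mapsto x_\beta+\bar a^{p^{j(\beta)}}$. We define an $\cO$-equivariant map $\iota$ to $Q$, on the constants if $F$ is ramified and on the polynomials of degree less than $p$ otherwise. If $F$ is ramified, let $\iota(1)$ be an additive map $\xi:\cO\to\F$ with $\xi(pa/\varpi)=\bar a$. If $F$ is unramified, let $\xi_0,\xi_1$ be the $p^{j(\beta)}$th powers of the first two Witt coordinates on $\cO=W(k)$, and put
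\[
\iota(x_\beta^i)=\xi_0^{i+1}/(i+1)\quad(i\le p-2),\qquad\iota(x_\beta^{p-1})=-\xi_1 .
\]
Equivariance follows from the addition law $(z+a)_1=z_1+a_1-\sum_{0<i<p}\frac1p\binom pi z_0^ia_0^{p-i}$.

Let $\Sigma\subset J\subset\Delta$ and $J^\circ=J\setminus\Sigma$. We consider $J$-dominant weights $\mu$ such that
\[
\mu_{\beta,j(\beta)}\ge c_\beta\quad(\beta\in\Sigma),\qquad c_\beta:=\mu_{\beta,j(\beta)}\le p-2\quad(\beta\in J^\circ).
\]
Let $S_J$ be the space of polynomials in $(x_\beta)_{\beta\in J}$ of degree at most $c_\beta$ in $x_\beta$. It is a $\ul B_J$-module, in which $u\in\ul U_J$ translates $x_\beta$ by $z_\beta(u_{j(\beta)})$, and $\prod x_\beta^{c_\beta-a_\beta}$ has weight $\mu-\sum a_\beta\beta[j(\beta)]$.

For $J$-dominant $\nu$, the function $A_\nu(ut\bar u)=\nu(t)$ on the big cell extends to $\ul L_J$. So does $z_\beta(u_i)A_{\eta_\beta[i]}$, which is a matrix coefficient. Therefore
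\[
\Phi_{J,\mu}(ut\bar u)=\mu(t)\prod_{\beta\in J}\bigl(x_\beta+z_\beta(u_{j(\beta)})\bigr)^{c_\beta}
\]
defines an element of the algebraic induction $\Ind_{\ul B_J}^{\ul L_J}S_J$. It is the unique highest weight vector of weight $\mu$ whose value at $1$ is $\prod x_\beta^{c_\beta}$. Let $V(J,\mu)$ be its span under $\ul L_{J^\circ}$. Restriction to $L_J(k)$, followed by $\iota$ in each variable, maps $\Ind S_J$ to $\cQ_J$ equivariantly for $L_{J,0}$. Let $R(J,\mu)$ be the image of $V(J,\mu)$.

\begin{lem}\label{lem:simple}
The $\ul L_{J^\circ}$-spans of $\Phi_{J,\mu}$ and of $A_\nu$ are simple. So is the $\ul G$-span of $\Phi_{\Delta,\lambda}$.
\end{lem}

\begin{proof}
Each span is a quotient of a Weyl module. If its radical is non-zero, then evaluation at $1$ is non-zero on the radical, which therefore shares a weight with the inducing module. For $A_\nu$, and for ramified $F$, this is absurd.

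In the other cases write $\mu$ for the highest weight. The strong linkage principle \cite[II.6.13]{Jan} gives an index $i$, a positive root $\delta$ and an integer $n>0$ such that
\[
n\equiv\RG{\mu_i+\eta,\delta^\vee}\pmod p,\qquad n\delta\le\sum_{j(\beta)=i}c_\beta\beta .
\]
So the support of $\delta$ has constant colour. Let $\gamma$ be its vertex nearest to the base vertex; then $n\le c_\gamma$. Every other vertex of the support has the colour of its parent, and so lies in $\Sigma$.

If $\delta=\gamma$, which is forced for $V(J,\mu)$, then $n\equiv c_\gamma+1$. Otherwise $\mu=\lambda$, and the vertices in $\Sigma$ contribute $0$ to $\RG{\lambda_i+\eta,\delta^\vee}$ modulo $p$. If $\gamma\in\Sigma$, then $n\equiv0$. If $\gamma\notin\Sigma$, then $\gamma$ is not a base vertex by the choice of colours, and (D2) gives $n\equiv c_\gamma+1$. Each case contradicts $0<n\le c_\gamma\le p-1$.
\end{proof}

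The $\ul G$-span of $\Phi_{\Delta,\lambda}$ thus restricts to $\sigma$. This defines $\varphi:\sigma\to\cQ_\Delta$, and $\varphi(\sigma)\supset R(\Delta,\lambda)$.

\subsection{Removing a vertex and carrying a digit}
In this subsection $F$ is unramified.

\begin{lem}\label{lem:remove}
Let $\alpha\in J^\circ$, and suppose that $\mu_{\beta,i}\le p-1$ for all $\beta\in J^\circ$ and all $i$. Then
\[
\Res_\alpha R(J,\mu)\supset R\bigl(J',\mu-(c_\alpha+1)\alpha[j(\alpha)]\bigr).
\]
\end{lem}

\begin{proof}
Write $c=c_\alpha$, $j=j(\alpha)$, $\Phi=\Phi_{J,\mu}$ and $V=V(J,\mu)$. The \emph{depth} of a vector of weight $\nu$ is the coefficient of $\alpha$ in $\sum_i(\mu_i-\nu_i)$. On $\ul L_{J'}$, a function of depth $c$ takes values in $S_{J'}$, and a function of greater depth vanishes.

Let $\delta$ run over the positive roots of $L_{J^\circ}$ in which $\alpha$ has coefficient $\deg\delta\ge1$. The element
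\[
y_{\delta,i}=-\sum_{a\in k^\times}a^{-p^i}u_\delta([a])
\]
lies in the augmentation ideal of $\F[N_0]$. It acts on $V$ as the sum of the products of divided powers $\prod_l\partial_{\delta,l}^{(m_l)}$ with $\sum m_lp^l\equiv p^i$ modulo $p^f-1$. So for $v$ of depth $m$, the vector $y_{\delta,i}v-\partial_{\delta,i}v$ is a sum of terms of depth greater than $m+\deg\delta$.

Since $V$ is simple and restricted, it is simple over the Lie algebra \cite[II.3.15]{Jan}. Its part of positive depth is therefore $\sum\partial_{\delta,i}V$. By descending induction on depth, every vector of depth at least $c+2$ is a sum of terms
\begin{equation}\label{eq:err}
y_{\delta,i}v'\qquad\text{with}\quad \mathrm{depth}(v')+\deg\delta\ge c+2 .
\end{equation}
These terms contribute nothing to \eqref{eq:res}. Indeed, if $\deg\delta\ge2$, then $z_\alpha$ vanishes on $\ell u_\delta(\cO)\ell^{-1}$. If $\deg\delta=1$, then $v'(\ell)=0$.

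Let $g\in\ul L_{J^\circ\setminus\alpha}$, and write $\Ad(g)\partial_{\alpha,j}=\sum_{\deg\delta=1}a_\delta\partial_{\delta,j}$. Put $y=\sum a_\delta y_{\delta,j}$ and $v=g\,\partial_{\alpha,j}^c\Phi$. As $\partial_{\alpha,j}^{c+1}\Phi=0$, the vector $yv$ is a sum of terms \eqref{eq:err}. This relation gives a cycle in $R(J,\mu)$. For $\deg\delta=1$ the function $z_\alpha(\ell u_\delta(a)\ell^{-1})$ is linear in $a$, and $\iota(1)=\xi_0$. So the residue is $\ell\mapsto\iota\Psi(\ell g)$, where
\[
\Psi(h)=dz_\alpha\bigl(\Ad(h_j)\partial_{\alpha,j}\bigr)\cdot(\partial_{\alpha,j}^c\Phi)(h)\qquad(h\in\ul L_{J'}).
\]
The function $\Psi$ is left $\ul U_{J'}$-equivariant and has weight $\mu-(c+1)\alpha[j]$. It is a highest weight vector, because $u_\alpha$ commutes with $\ov U\cap L_{J'}$. Its value at $1$ is $c!\prod_{\beta\in J'}x_\beta^{c_\beta}$. Hence $\Psi=c!\,\Phi_{J',\mu-(c+1)\alpha[j]}$, and the lemma follows by varying $g$.
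\end{proof}

The new weight need not be restricted. The next lemma corrects this. Put $b_\beta=\mu_{\beta,j(\beta)+1}$.

\begin{lem}\label{lem:carry}
Let $X\subset J^\circ$. Suppose that the digits of $\mu$ on $J^\circ$ are at most $p-1$, except that $p\le b_\beta<2p$ for $\beta\in X$. Put
\[
\nu=\sum_{\beta\in X}\eta_\beta[j(\beta)+1],\qquad\nu^+=\sum_{\beta\in X}\eta_\beta[j(\beta)+2],\qquad\mu'=\mu-p\nu+\nu^+.
\]
\begin{enumerate}
\item If $f\ge3$, then $R(J,\mu)\supset R(J,\mu')$.
\item If $f=2$ and $c_\beta\ge1$ for all $\beta\in X$, then $R(J,\mu)\supset R\bigl(J,\mu'-\sum_{\beta\in X}\beta[j(\beta)]\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Phi=\Phi_{J,\mu-p\nu}$, so that $\Phi_{J,\mu}=\Phi A_\nu^p$. By Lemma \ref{lem:simple} and Steinberg's tensor product theorem \cite[II.3.17]{Jan}, $V(J,\mu)$ is the product of the $\ul L_{J^\circ}$-spans of $\Phi$ and of $A_\nu^p$. The spans of $A_\nu^p$ and $A_{\nu^+}$ have the same restriction to $L_J(k)$. So $R(J,\mu)$ is the image of the product $V'$ of the spans of $\Phi$ and of $A_{\nu^+}$. In case (1), $V'$ contains $\Phi A_{\nu^+}=\Phi_{J,\mu'}$.

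In case (2), write $\partial_\beta=\partial_{\beta,j(\beta)}$. Vertices of $J^\circ$ of the same colour are not adjacent, so the copies of $\mathrm{SL}_2$ attached to the pairs $(\beta,j(\beta))$ commute. For $\beta\in X$, the vectors $\Phi$ and $A_{\nu^+}$ have weights $c_\beta$ and $1$ for this copy. Hence
\[
\prod_{\beta\in X}(\partial_\beta\otimes1-c_\beta\cdot1\otimes\partial_\beta)\,(\Phi\otimes A_{\nu^+})
\]
is a highest weight vector for $\ul L_J$, of weight $\mu''=\mu'-\sum_X\beta[j(\beta)]$. Its image in $V'$ has value $\prod_{X}c_\beta x_\beta^{c_\beta-1}\prod_{J\setminus X}x_\beta^{c_\beta}$ at $1$. So that image is a non-zero multiple of $\Phi_{J,\mu''}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:wt}}
Starting from $(\Delta,\lambda)$, we first remove the vertices outside $\Sigma$ by Lemma \ref{lem:remove}. After each removal we carry digits by Lemma \ref{lem:carry} until the weight is restricted on $J^\circ$. Initially all digits outside $\Sigma$ are at most $p-2$. The digits on $\Sigma$ never decrease. If $F$ is ramified, there is nothing to remove at this stage.

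\emph{Unramified $F$ with $f\ge3$.} Remove the vertices in order of distance from the base vertices. Then $b_\beta$ increases only when the parent of $\beta$ is removed, and it stays below $2p$. One carry restores restrictedness, since it adds $1$ to a digit which is at most $p-2$.

\emph{Unramified $F$ with $f=2$.} Call $\beta\notin\Sigma$ \emph{null} if initially $c_\beta=0$. Remove first the null vertices and then the others, each group in order of distance from the base vertices. For a remaining neighbour $\beta\notin\Sigma$ of $\gamma$, removing $\gamma$ adds $(c_\gamma+1)|\RG{\gamma,\beta^\vee}|$ to $b_\beta$. A carry at $\gamma$ lowers $b_\gamma$ by $p$, lowers $c_\gamma$ by $1$, and adds $|\RG{\gamma,\beta^\vee}|$ to $b_\beta$.

Define the \emph{load} of a remaining vertex $\beta$ to be the initial value of $b_\beta$ plus everything added to it so far. We claim that all loads are at most $2p-1$, and that loads of null vertices are at most $p-1$. As long as this holds, each vertex carries at most once, null vertices never carry, and Lemma \ref{lem:carry}(2) applies whenever it is needed.

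We prove the claim by induction on the number of steps. The parent $\gamma$ of $\beta$ contributes in total at most the initial value of $c_\gamma+1$, which is at most $p-1$. A child $\gamma$ contributes at most $|\RG{\gamma,\beta^\vee}|$: either it is null, or it is removed after $\beta$ and carries at most once. By (D1), the load is at most $(p-2)+(p-1)+2$, or $(p-2)+3$ for a base vertex. Now let $\beta$ be a remaining null vertex. Only null vertices have been removed, so its parent has contributed at most $1$. None of its descendants has been removed. None has carried either, since the first to do so would have received no contribution. So the load of $\beta$ is at most $p-1$, and the claim follows.

\emph{The vertices in $\Sigma$.} In all cases we have reached $J=\Sigma$. The iterated residue contains a function $w=\iota\circ\Phi$ with $\Phi:L_J(k)\to S_J$, such that $\prod_Jx_\beta^{c_\beta}$ has non-zero coefficient in $\Phi(1)$. For $\alpha\in J$, take $y=u_\alpha(p/\varpi)-1$ if $F$ is ramified and $y=u_\alpha(p)-1$ otherwise. Then $yw=0$, because $w$ factors through $L_J(k)$.

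Write $z_\alpha(\ell u_\alpha(a)\ell^{-1})=\kappa(\ell)a$, and let $\Phi'(\ell)$ be the coefficient of $x_\alpha^{c_\alpha}$ in $\Phi(\ell)$. By \eqref{eq:res}, the residue is $\bar\kappa\cdot\iota\Phi'$ in the ramified case and $-\bar\kappa^{p^{j(\alpha)+1}}\iota\Phi'$ in the unramified case. As $\kappa(1)=1$, this is a function of the same kind for $J'$. Repeating, we reach a non-zero $T_0$-stable space of functions on $T(k)$, and such a space contains a character. \qed

\section{Global methods}\label{sec:global}

\subsection{Global setup}
Choose a totally real field $E$ with a place $v$ such that $E_v=F$. By Krasner's lemma, we can take $v$ to be the only place above $p$. After a real quadratic extension split at $v$, we can instead have a second place above $p$. By \cite[Theorem B]{BH}, there is a group $\mathbb G$ over $E$ which is compact at infinity and has $\mathbb G_{E_v}\simeq G^{\rm der}$.

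Let $\cK=\prod_{w\ne v}\cK_w$ be a compact open subgroup of $\mathbb G(\mathbb A_E^{\infty,v})$ with one torsion-free factor. Then $\Gamma=\mathbb G(E)\cap\cK$ is a torsion-free cocompact lattice in $G^{\rm der}$. Let $Z_\varpi$ be the group of elements $\lambda(\varpi)$ with $\lambda$ a central cocharacter. For a finite-dimensional representation $\Lambda$ of $\Gamma$ over $D$, put
\[
\Omega=\Ind_{\Gamma Z_\varpi}^G\Lambda,
\]
where $Z_\varpi$ acts trivially. The restriction of $\Omega$ to $K$ is a finite sum of copies of $C^\infty(K)\otimes\Lambda$. So $\Omega$ is admissible, and it is injective as a smooth representation of $K$ over $\F$.

\subsection{Ordinary parts}\label{sub:ord}
For $I\subset\Delta$, let $U^I$ be the kernel of $(z_\beta)_{\beta\in I}:U_0\to\cO^I$. Then $\cind_K^G\cC_{\Delta,I}=C_c^\infty(U^I\backslash G)$. For a dominant cocharacter $\lambda$ orthogonal to $I$ and $t=\lambda(\varpi)$, define a $G$-endomorphism of this space by
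\[
(\sU_\lambda h)(g)=\sum_{u\in t^{-1}U^It\backslash U^I}h(tug).
\]
These operators satisfy $\sU_\lambda\sU_\mu=\sU_{\lambda+\mu}$ and are compatible with the inclusions given by $I'\subset I$. They preserve $C_c^\infty(K_nU^I\backslash G)$, by the Iwahori decomposition of $K_nU^I$.

For $I=\Delta\setminus\beta$, summation over $N_0^\beta\backslash N^\beta$ turns $\sU_{\omega_\beta}$ into left translation by $t=\omega_\beta(\varpi)$. A compactly supported function killed by this summation is already killed by summation over $N_0^\beta\backslash t^mN_0^\beta t^{-m}$ for large $m$, and so by $\sU_{\omega_\beta}^m$. We obtain an embedding
\begin{equation}\label{eq:ord}
C_c^\infty(K_nU^I\backslash G)[\sU_{\omega_\beta}^{-1}]\hookrightarrow\Ind_{P^\beta}^GC_c^\infty\bigl((U^I\cap L^\beta)\backslash L^\beta\bigr).
\end{equation}

Fix a character $\eps$ of $T(k)$. Put $\Iw=K_1B_0$ and $\cI_\eps=\cind_{\Iw}^G\eps\subset C_c^\infty(U_0\backslash G)$. Inverting all $\sU_\lambda$ on $\cI_\eps$ gives $\Ind_B^G\cind_{T_0}^T\eps$, with $\sU_\lambda$ acting as $\lambda(\varpi)$ \cite[Theorem 1.3]{HV}. Let $\cR$ be the monoid algebra over $\F$ of dominant cocharacters modulo central ones. It is a domain, and it acts through the $\sU_\lambda$ on the finite-dimensional $D$-space $\Hom_G(\cI_\eps,\Omega)$. Fix a sufficiently regular dominant $\lambda_0$, and put
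\[
a_0=\sU_{\lambda_0}\prod_{\beta\in\Delta}(\sU_{\lambda_0+\beta^\vee}-\sU_{\lambda_0})\in\cR .
\]
A \emph{generic eigenspace} is a simple $D\otimes\cR$-submodule $V\subset\Hom_G(\cI_\eps,\Omega)$ with $a_0V\neq0$. All $\sU_\lambda$ are then invertible on $V$. So $V$ is a simple representation of $T$, in which $T_0$ acts by $\eps$ and $\lambda(\varpi)$ acts by $\sU_\lambda$.

\begin{prop}\label{prop:adapt}
For each generic eigenspace $V$, there is an adapted map $\theta:\cC_\Delta\to Y=\Omega$ with $(Y_\eps)_U\simeq V$.
\end{prop}

\begin{proof}
We first show that $\Ind_B^GV$ is simple. By Schur's lemma, the image of $\F[T]$ generates a commutative field $C$ of endomorphisms of $V$. Then $T$ acts by a character $\psi:T\to C^\times$ with $\psi\circ\beta^\vee\ne1$ for $\beta\in\Delta$. By \cite[Theorem 1]{AHHV}, $\Ind_B^G\psi$ is absolutely irreducible over $C$. Let $X$ be a simple subrepresentation of $\Ind_B^GV=\Ind_B^G\psi\otimes_CV$. The sum $\sum_{c\in C}cX$ has the form $\Ind_B^G\psi\otimes_CV'$ with $V'$ stable under $D$, so it is everything. Thus $\Ind_B^GV$ is semisimple. As $(\Ind_B^GV)_U=V$, its endomorphism ring is a division ring, so it is simple. Consequently, the image of any non-zero $h\in V$ spans a copy of $\Ind_B^GV$ in $\Omega$. Fix such an $h$.

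The space $\Hom_K(\cC_{\Delta,I},\Omega)$ is the inverse limit of the finite-dimensional spaces $\Hom_G(C_c^\infty(K_nU^I\backslash G),\Omega)$. Let $e_I$ be the Fitting projector onto the part where $\sU_{\omega_\beta}$ is invertible for all $\beta\notin I$. We construct compatible maps $\theta_I:\cC_{\Delta,I}\to\Omega$ with $e_I\theta_I=\theta_I$, by induction on $I$.

For $I=\emptyset$, extend $h$ from $\Ind_{B(k)}^{G(k)}\eps$ by injectivity and apply $e_\emptyset$, which does not change $h$. For general $I$, a vector space splitting $C^\infty(\cO)=\F\oplus Q$ and a continuous section of $K\to U_0\backslash K$ decompose $\cC_{\Delta,I}$ as a direct sum indexed by the subsets of $I$. Each $\cC_{\Delta,I'}$ is the partial sum over the subsets of $I'$. So the $\theta_{I'}$ with $I'\subsetneq I$ glue to a $K$-map on $\sum_{I'}\cC_{\Delta,I'}$. Extend it by injectivity and apply $e_I$, which fixes each $\theta_{I'}$.

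Put $\theta=\theta_\Delta$. By \eqref{eq:ord}, $Y^\beta$ is an increasing union of quotients of representations as in Lemma \ref{lem:ind}(2). So $\theta$ is adapted, and $Y_\eps\simeq\Ind_B^GV$.
\end{proof}

\subsection{Ordinary eigenvalues}

\begin{prop}\label{prop:trans}
For suitable $D$, $\Gamma$ and $\Lambda$, there is a generic eigenspace with annihilator $0$ in $\cR$.
\end{prop}

\begin{proof}
Take $E$ with a second place $v'\mid p$, and take $\cK_{v'}$ to be a uniform pro-$p$ group. Then $\F[\![\cK_{v'}]\!]$ is a noetherian domain containing $\F[\Gamma]$. Let $\Lambda$ be its skew field of fractions, with $\Gamma$ acting on the left and $D=\Lambda^{\rm op}$ acting by right multiplication.

The coinvariants $(\cI_\eps)_{Z_\varpi}$ form a finite free $\F[\Gamma]$-module. The ring $\cR$ acts faithfully on it, as one sees after inverting the $\sU_\lambda$. Since $\F[\Gamma]\subset\Lambda$, the ring $\cR$ acts faithfully on $H=\Hom_G(\cI_\eps,\Omega)=\Hom_\Gamma((\cI_\eps)_{Z_\varpi},\Lambda)$. This $D\otimes\cR$-module has finite length. Choose $0\neq a\in\cR$ killing every composition factor whose annihilator is non-zero. For large $n$, the element $a$ acts bijectively on $a^nH\ne0$. Any simple submodule of $a^nH$ has the required property.
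\end{proof}

\begin{prop}\label{prop:dense}
Let $D=\F$. There is a lattice $\Gamma$ such that, for every $0\ne a\in\cR$, some $\Lambda$ gives a generic eigenspace on which $a$ is non-zero.
\end{prop}

The proof needs two facts about the ring $\cW=W(\F)$.

\begin{lem}\label{lem:trace}
\begin{enumerate}
\item If a matrix $A$ over $\cW$ is nilpotent modulo $p$, then $p^{m+1}$ divides $\operatorname{tr}A^{p^m}$.
\item Let $H$ be a finite group. A class function $H\to\cW$ which depends only on prime-to-$p$ parts is a $\cW$-linear combination of characters of $\cW[H]$-lattices.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $A=A_0+pA_1$ with $A_0$ nilpotent, and expand the trace. A word which involves $A_1$ and has $p^i$ distinct rotations involves $A_1$ at least $p^{m-i}$ times. Now use $i+p^{m-i}\ge m+1$.

(2) The irreducible Brauer characters $\phi$ have linearly independent reductions. So they form a $\cW$-basis of the class functions on $p$-regular elements. Each function $s\mapsto\phi(s_{p'})$ is a virtual character \cite[Theorem 43]{Ser} with values in $\cW$. It is realized over $\cW[1/p]$, because the finite extensions of this field have trivial Brauer group \cite[\S12.2]{Ser}.
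\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
Take $E$ with a single place above $p$, and take one factor $\cK_{w_0}$ to be torsion-free and pro-$\ell$, with $\ell\ne p$. Replacing $a$ by $aa_0$, it suffices to find $\Lambda$ such that $a$ is not nilpotent on $\Hom_G(\cI_\eps,\Omega)$. Suppose that there is none. Write $a=\sum a_\lambda\sU_\lambda$. Every $\lambda$ which occurs is regular. Let $\mu$ be the largest one, for some total order on the group of cocharacters modulo central ones.

\emph{Step 1: a hyperbolic element.} By weak approximation, $\mathbb G$ has a maximal $E$-torus $\mathbb S$ which splits over $F$ \cite[\S7.1]{PR}. It is compact at infinity, so $\Gamma\cap\mathbb S(F)$ is cocompact in $\mathbb S(F)$. After replacing $a$ by a power, we find $\gamma\in\Gamma\cap\mathbb S(F)$ which is $G$-conjugate to an element of $s_0\mu(\varpi)Z_\varpi$, with $s_0\in T_0$. Every positive power of $\gamma$ has centralizer $\mathbb S$ in $\mathbb G$. Hence a geometric conjugate of $\gamma$ is determined by its $n$th power, for any $n\geq1$.

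\emph{Step 2: the trace formula.} Lift $\eps$, $\cI_\eps$ and the $\sU_\lambda$ to $\cW$, and lift $a$ to an element $\tilde a$ with the same support. Let $b$ be a combination of the $\sU_\lambda$, with kernel function $k_b$ on $G/Z_\varpi$. For a $\cW[\Gamma]$-lattice $\Lambda$, the trace of $b$ on $\Hom_{\Gamma Z_\varpi}(\cI_\eps,\Lambda)$ is
\[
\sum_{[\delta]}O_\delta(b)\operatorname{tr}(\delta\mid\Lambda),\qquad O_\delta(b)=\sum_{x\in \Iw Z_\varpi\backslash G/\Gamma_\delta}k_b(x\delta^{-1}x^{-1}).
\]
Here $[\delta]$ runs over the conjugacy classes of $\Gamma$, the group $\Gamma_\delta$ is the centralizer, and only finitely many terms are non-zero.

For regular $\lambda$, the kernel of $\sU_\lambda$ is supported on $\Iw\lambda(\varpi)^{-1}\Iw Z_\varpi$. Every element of $\Iw\lambda(\varpi)\Iw$ is $\Iw$-conjugate into $T_0\lambda(\varpi)$ \cite[\S5]{Cas}. So if $\delta\in\Gamma$ is $G$-conjugate to $\gamma$, then $O_{\delta^n}(\sU_\lambda)=0$ unless $\lambda=n\mu$. In that case the contributing points of $\Iw Z_\varpi\backslash G$ form a single orbit under the centralizer of $\delta$ in $G$, and this orbit does not depend on $n$. Let $m_\delta>0$ be the number of $\Gamma_\delta$-orbits in it. Then
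\begin{equation}\label{eq:orb}
O_{\delta^n}(\tilde a^n)=u^nm_\delta,\qquad u=\tilde a_\mu\,\eps(s_0)^{-1}\in\cW^\times .
\end{equation}

\emph{Step 3: conjugacy classes.} For $\delta,\delta'\in\Gamma$, write $\delta\approx\delta'$ if their prime-to-$p$ parts in the profinite group $\cK$ are conjugate. We claim that $\delta\mapsto\delta^{p^m}$ is a bijection from $\{\delta\approx\gamma\}$ to $\{\delta'\approx\gamma^{p^m}\}$, and that each $\delta\approx\gamma$ is $G$-conjugate to $\gamma$.

Let $\delta'\approx\gamma^{p^m}$. No $w\ne v$ divides $p$, so $p$-parts of elements of $\cK_w$ have finite order. Hence there are $g_w\in\cK_w$ and $n_w\ge0$ such that $\delta'$ and $g_w\gamma^{p^m}g_w^{-1}$ have the same $p^{n_w}$th power. We can take $n_{w_0}=0$, so $\delta'$ is geometrically conjugate to $\gamma^{p^m}$. By Step 1, there is a unique geometric conjugate $\delta$ of $\gamma$ with $\delta^{p^m}=\delta'$. Uniqueness shows that $\delta\in\mathbb G(E)$, and that $\delta=g_w\gamma g_w^{-1}$ for all $w\neq v$. So $\delta\in\Gamma$ and $\delta\approx\gamma$. The case $m=0$ shows that every $\delta\approx\gamma$ is geometrically conjugate to $\gamma$, which gives injectivity. It is then $G$-conjugate to $\gamma$, since $H^1(F,\mathbb S)=1$. This proves the claim.

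\emph{Step 4: the contradiction.} By \eqref{eq:orb}, there are finitely many classes $[\delta]$ with $\delta\approx\gamma$. Let $h$ be the sum of their $m_\delta$, a positive integer. For every $m$, Step 3 gives
\[
\sum_{[\delta'],\ \delta'\approx\gamma^{p^m}}O_{\delta'}(\tilde a^{p^m})=u^{p^m}h .
\]
Choose a finite quotient of $\cK$ which detects the relation $\approx$ on the finitely many classes with $O_{\delta'}(\tilde a^{p^m})\ne0$. By Lemma \ref{lem:trace}(2), the left side is a $\cW$-linear combination of traces of $\tilde a^{p^m}$ for lattices $\Lambda$. By our supposition and Lemma \ref{lem:trace}(1), it is divisible by $p^{m+1}$. So $p^{m+1}$ divides $h$ for every $m$, which is absurd.
\end{proof}

\section{The main result}

Suppose that $G$ is not a torus, and fix a Serre weight $\sigma$. After an unramified twist, $Z_\varpi$ acts trivially on $\USS(\sigma)=M/\fm M$, where $\fm=\ker\chi$. Take $\varphi$, $\alpha_1,\dots,\alpha_r$ and $\eps$ from Proposition \ref{prop:wt}. Put $N=N^{\alpha_1}$ and $t=\omega_{\alpha_1}(\varpi)$.

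\begin{prop}\label{prop:key}
Let $V\subset\Hom_G(\cI_\eps,\Omega)$ be a generic eigenspace, and let $\fq$ be its annihilator in $\F[t^{\pm1}]$, a prime ideal. Then $\USS(\sigma)\otimes_\F D$ has a simple admissible subquotient $\pi$ which is not Eisenstein and satisfies $H_1(N,\pi)_\fq\ne0$. Moreover, $\USS(\sigma)$ has a non-zero map to a quotient of $\Omega$.
\end{prop}

\begin{proof}
Let $\theta:\cC_\Delta\to Y=\Omega$ be as in Proposition \ref{prop:adapt}. As $\ov Y$ is admissible, $\Hom_K(\sigma,\ov Y)=\Hom_G(M,\ov Y)$ is finite-dimensional over $D$. The Fitting decomposition gives
\[
\ov\theta\varphi=h_0+\sum_{\beta\in\Delta}h_\beta,
\]
where every $T_\beta$ is nilpotent on $h_0$, and $h_\beta$ lies in a $D$-subspace on which $T_\beta$ is bijective. By \eqref{eq:HV} and Lemma \ref{lem:ind}(2), the span $Dh_\beta(M)$ is Eisenstein. The map $h_0$ factors through $M/\fm^nM$ for some $n$. So $X=Dh_0(M)$ has a finite filtration by quotients of $\USS(\sigma)\otimes D$. It suffices to find $\pi$ among the subquotients of $X$. This also gives $h_0\neq0$, and hence a non-zero element of $\Hom_G(M,\ov Y)$ killed by $\fm$.

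Suppose that there is no such $\pi$. By Proposition \ref{prop:hom}, $H_1(N,\pi)_\fq$ is then Eisenstein for every simple subquotient $\pi$ of $X$; note that localization is a filtered colimit. Being admissible, $X$ has a transfinite filtration with simple quotients. Hence $H_1(N,Z)_\fq$ is Eisenstein for $Z=X+\sum_\beta Dh_\beta(M)$.

Apply Lemma \ref{lem:step} with $R=\varphi(\sigma)$ and $\alpha=\alpha_1$, and localize at $\fq$. We obtain an adapted map $\cC_{\Delta\setminus\alpha_1}\to Y'_\fq$ under which $\Res_{\alpha_1}(R)$ lands in an Eisenstein subrepresentation of $\ov{Y'_\fq}$. But the $U_{\Delta\setminus\alpha_1}$-coinvariants of $(Y'_\fq)_\eps$ are $((Y_\eps)_U)_\fq\simeq V\ne0$. This contradicts Proposition \ref{prop:nonEis}.
\end{proof}

\begin{thm}\label{thm:main}
Let $F\ne\Qp$ be a finite extension of $\Qp$, let $G$ be a split connected reductive group over $F$ which is not a torus, and let $\sigma$ be a Serre weight.
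\begin{enumerate}
\item $\USS(\sigma)$ is not admissible.
\item $\USS(\sigma)$ has infinitely many non-isomorphic irreducible admissible supersingular subquotients.
\item $\USS(\sigma)$ has an irreducible admissible quotient.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Apply Proposition \ref{prop:key} to the eigenspace of Proposition \ref{prop:trans}, for which $\fq=0$. We get a simple subquotient $\pi$ of $\USS(\sigma)\otimes D$ such that $H_1(N,\pi)$ is not a torsion $\F[t^{\pm1}]$-module. Suppose that $\USS(\sigma)$ is admissible. Then it has a transfinite filtration by irreducible admissible representations $\pi_0$. These satisfy $\End_G(\pi_0)=\F$, so each $\pi_0\otimes D$ is simple, and $\pi$ is one of them. But $H_1(N,\pi_0\otimes D)=H_1(N,\pi_0)\otimes D$ is torsion by Theorem \ref{thm:adm}. This is a contradiction.

(2) Take $D=\F$. Apply Proposition \ref{prop:dense} to the non-zero polynomials in $\sU_{\omega_{\alpha_1}}$. This gives generic eigenspaces with infinitely many different maximal ideals $\fq$. For each of them, Proposition \ref{prop:key} gives an irreducible admissible non-Eisenstein subquotient $\pi$ of $\USS(\sigma)$ with $H_1(N,\pi)_\fq\ne0$. By Theorem \ref{thm:adm}, a given $\pi$ occurs for only finitely many $\fq$. By Lemma \ref{lem:ind}(1), $\pi$ is not a subquotient of the parabolic induction of an irreducible admissible representation of a proper Levi subgroup. So it is supersingular by \cite[Theorem 5]{AHHV}.

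(3) With $D=\F$, the last assertion of Proposition \ref{prop:key} gives a non-zero admissible quotient of $\USS(\sigma)$. It is finitely generated, so it has an irreducible quotient.
\end{proof}

\begin{cor}\label{cor:main}
Let $F\ne\Qp$ and let $G$ be split. For a Serre weight $\sigma$ and a character $\chi$ of $\cH(\sigma)$, the following are equivalent: $M(\sigma,\chi)$ is admissible; $M(\sigma,\chi)$ has finite length; $\chi$ is ordinary.
\end{cor}

\begin{proof}
Let $J=\{\beta\mid\chi(T_\beta)=0\}$. Then $\sigma$ and $\chi$ define a universal supersingular representation $\tau$ of $L_J$. By \cite[Theorem 6]{AHHV}, $M(\sigma,\chi)$ has a finite filtration with quotients $\Ind_{P_e}^G({}^e\tau\otimes\mathrm{St}_P^{P_e})$, for $L_JB\subset P\subset P_e$. Here ${}^e\tau$ is an extension of $\tau$ to a parabolic subgroup $P_e$, on which $P_e$ acts through a quotient of $L_J$, and $\mathrm{St}_P^{P_e}$ is a generalized Steinberg representation.

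If $J=\emptyset$, these are subquotients of a principal series, and so are admissible of finite length. If $J\ne\emptyset$, then $\tau$ is non-admissible and of infinite length by Theorem \ref{thm:main}. The same then holds for the subquotient $\Ind_{P_e}^G{}^e\tau$, and hence for $M(\sigma,\chi)$.
\end{proof}

\begin{rmk}\label{rmk:Qp}
The hypothesis $F\ne\Qp$ cannot simply be dropped, by \cite{Br}. It is used twice. Proposition \ref{prop:hom}(1) needs $H_1(F,C_c^\infty(F))=0$. Section \ref{sec:wt} needs either two colours or an additive character of $\cO$ which does not factor through $k$. We expect $\USS(\sigma)$ to be non-admissible over $\Qp$ whenever $G$ has a simple factor of rank at least two, but the present argument does not prove this.
\end{rmk}

\end{document}
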